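\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
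\newcommand{\Av}[1]{\Big\langle #1 \Big\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}
\title[Zero modes and the stability of matter]{Zero modes determine the threshold for the stability of matter in magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fr\"ohlich, Lieb and Loss expressed the critical charge of a one-electron atom in a self-generated magnetic field through zero modes of the Dirac operator. We prove a counterpart for bulk matter. For every nuclear charge $Z$, stability of matter breaks down at exactly the value of the fine structure constant $\alpha$ at which a local energy inequality for many-electron states built from square integrable zero modes breaks down. For small $\alpha$ the criterion reduces to a single nucleus: the critical value of $Z\alpha^2$ for matter converges to a constant $\kappa_*$, given by a variational problem for zero modes, above which a single atom already collapses. We show that $0.54<\kappa_*\le 9\pi^2/8$.
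\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Portmann, Sok and Solovej \cite{PSS} used magnetic fields concentrated near a link to produce new zero modes, that is, square integrable solutions of $\sigma\cdot(-i\nabla+\bA)\psi=0$ on $\R^3$. Behind their work, and behind much of the subject, stands the problem of the stability of matter. An electron in a zero mode has no kinetic energy, so only the energy of the magnetic field keeps it from falling into a nucleus.

In this paper we prove that zero modes account for all of the instability of bulk matter. We identify the boundary of the stability region in terms of zero modes alone, and we determine its asymptotics for small fine structure constant.

\subsection{Overview}
Fr\"ohlich, Lieb and Loss \cite{FLL} considered one electron and one nucleus, with the Pauli kinetic energy and the field energy $\eps\int|\bB|^2$, where $\eps=(8\pi\alpha^2)^{-1}$. They proved that the energy is bounded below for $Z<Z_c$ and unbounded for $Z>Z_c$, where
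\begin{equation}\label{eq:FLL}
Z_c=\inf\Big\{\frac{\eps\int|\bB|^2}{\int|\psi|^2/|x|}:\ \sigma\cdot(-i\nabla+\bA)\psi=0,\ \norm{\psi}_2=1\Big\}.
\end{equation}
The zero mode of Loss and Yau \cite{LoY} gives $Z_c\alpha^2\le 9\pi^2/8$. Lieb and Loss \cite{LL} found that many nuclei cause collapse for $\alpha>6.67$, however small $Z$ is.

Stability of matter asks for a lower bound on the energy that is linear in the number of particles. It was proved for small coupling by Fefferman \cite{Fef} and by Lieb, Loss and Solovej \cite{LLS}. The latter obtained it for $Z\alpha^2\le0.041$ and $\alpha\le0.06$, and for $Z\le1050$ at $\alpha=1/137$. See \cite{LS} for an account and \cite{RSS} for a recent extension to non-Abelian fields. These results give sufficient conditions, and to our knowledge the actual threshold for matter has not been identified in any regime. A smallness condition that is not optimal also enters the theory of large atoms in \cite{EFS}. In contrast, relativistic matter is known to be stable up to the critical charge of one atom when $\alpha$ is small \cite{LY,FLS}.

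Much has been learned about zero modes in the meantime. They occur with any multiplicity \cite{AMN,ES}. Frank and Loss \cite{FL} bounded $\norm{\bB}_{3/2}$ and $Z_c$ from below, and Wang and Zhang \cite{WZ} found the sharp bound on $\norm{\bB}_{3/2}$. Closest to our results is the work of Gontier and Lahbabi \cite{GL}. In the reduced Hartree--Fock approximation they express the critical coupling of a given molecule or periodic crystal through a variational problem for zero modes.

Formula \eqref{eq:FLL} comes from compactness: a collapsing sequence of states, seen on its own length scale, converges to a zero mode. For matter this argument is not available. The number of particles diverges along the sequence, different regions may collapse on unrelated scales, and these regions are coupled by the Coulomb force and by the conservation of magnetic flux.

\subsection{Main results}
Our first result, Theorem~\ref{thm:main}, holds for all $Z$ and $\alpha$. Take any number of nuclei and any many-electron state made of exact zero modes, and add up the Coulomb energy and the field energy inside a box. If this sum is bounded below by a multiple of the number of particles in the box, then matter is stable for every smaller value of $\alpha$. If it is not, then matter is unstable. No kinetic energy appears in the criterion.

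The proof cuts space into cubes whose size follows the local density of particles, in such a way that only an arbitrarily small fraction of the electric and magnetic energy is lost. Compactness can then be used in each cube.

Our second result, Theorem~\ref{thm:small}, says that as $\alpha\to0$ matter is stable up to the value $\kappa_*$ of $Z\alpha^2$ at which a single atom collapses. The constant $\kappa_*$ is given by \eqref{eq:FLL} with $|\psi|^2$ replaced by the density of all zero modes of the field. Proposition~\ref{prop:kappa} gives $\kappa_*>0.54$.

\subsubsection*{\bf Convention:}
We use the units of \cite{LLS}. The open ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. The letter $C$ denotes constants that may change from line to line and never depend on the state or on the number of particles. The side length of a cube $Q$ is $l(Q)$.

\section{Zero modes and the stability of matter}

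\subsection{The model}
For a real vector field $\bA\in H^1_{\loc}(\R^3)^3$ we write $\bB=\nabla\times\bA$ and $\cD_{\bA}=\sigma\cdot(-i\nabla+\bA)$. The potentials of finite energy are
\[
\cA:=\{\bA\in L^6(\R^3)^3:\ \nabla\bA\in L^2\}.
\]
For $\bA\in\cA$ the operator $\cD_{\bA}$ is self-adjoint on $H^1(\R^3)^2$, with core $C_c^\infty(\R^3)^2$. We have $\int|\bB|^2\le\int|\nabla\bA|^2$, with equality in the Coulomb gauge.

A \emph{state} consists of a potential $\bA$, distinct points $R_1,\dots,R_K\in\R^3$ and a normalized $\Psi\in\bigwedge^NL^2(\R^3)^2$, where $N,K\ge0$. Expectations in $\Psi$ are denoted by $\av{\cdot}$. The index $j$ runs over the electrons, and $a,b$ run over all $N+K$ particles, with positions $x_a$ and charges $q_a\in\{-1,Z\}$. For a real function $f$ we put
\[
V[f]:=\sum_{a<b}\frac{q_aq_b\,f(x_a)f(x_b)}{|x_a-x_b|},\qquad V:=V[1].
\]
A state is \emph{admissible} if $\bA\in\cA$ and $\Psi\in H^1$. Its kinetic energy and field energy are
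\[
T:=\sum_{j=1}^N\norm{\cD_{\bA}^{(j)}\Psi}^2,\qquad \eps F:=\frac{1}{8\pi\alpha^2}\int_{\R^3}|\bB|^2 .
\]
We say that \emph{matter is stable} at $(Z,\alpha)$ if there is a $C$ such that
\begin{equation}\label{eq:stable}
T+\av{V}+\eps F\ge-C(N+K)
\end{equation}
for all admissible states. Dividing all lengths by $\lambda$ multiplies $T$ by $\lambda^2$, and $\av V$ and $F$ by $\lambda$. Hence \eqref{eq:stable} follows from the same inequality with any positive constant in front of $T$.

\subsection{The local energy of zero modes}
For $\bA\in H^1_{\loc}$ let $\ker\cD_{\bA}$ be the closed space of $\psi\in L^2(\R^3)^2$ with $\cD_{\bA}\psi=0$ as distributions. Let $P_{\bA}$ be the orthogonal projection onto it, and let $\varrho_{\bA}=\sum_i|\psi_i|^2$, where $(\psi_i)$ is an orthonormal basis of $\ker\cD_{\bA}$. A \emph{zero-mode state} is a state with $\Psi\in\bigwedge^N\ker\cD_{\bA}$.

A field that fills a macroscopic sample has infinite energy in the limit, so we measure energies locally. For a bounded open set $U$ let
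\[
F_U(\bB):=\inf\Big\{\int_{\R^3}|\nabla\times\bA'|^2:\ \bA'\in\cA,\ \nabla\times\bA'=\bB\text{ in }U\Big\}
\]
be the least energy needed to create the field $\bB$ in $U$. For any set $G$ let $\cN(G)$ be the expected number of particles, electrons and nuclei, in $G$.

\medskip
\paragraph{\bf Condition (Z)}
For every open rectangular box $U$ and every $\theta\in C_c^\infty(U;[0,1])$ there is a constant $C_0$ such that all zero-mode states satisfy
\begin{equation}\label{eq:Z}
\av{V[\theta]}+\eps F_U(\bB)\ge-C_0\,\cN(U).
\end{equation}

The left side is finite, see \eqref{eq:pauli} below. Condition (Z) becomes weaker when $\alpha$ decreases. We denote by $\alpha_c(Z)$ the supremum of the $\alpha$ for which it holds.

\subsection{The threshold}
\begin{theorem}\label{thm:main}
Let $Z>0$ and $\alpha>0$.
\begin{enumerate}
\item If matter is stable at $(Z,\alpha)$, then Condition {\rm(Z)} holds at $(Z,\alpha)$.
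\item If Condition {\rm(Z)} holds at $(Z,\alpha)$, then matter is stable at $(Z,\alpha')$ for all $\alpha'<\alpha$.
\end{enumerate}
Thus matter is stable for $\alpha<\alpha_c(Z)$ and unstable for $\alpha>\alpha_c(Z)$.
\end{theorem}

\begin{rem}
A zero-mode state with $\bA\in\cA$ and $\av V+\eps F<0$ violates \eqref{eq:Z} once it is shrunk enough. This is the mechanism of \cite{FLL,LL}. We do not know whether such finite systems already determine $\alpha_c(Z)$, and we make no claim at $\alpha=\alpha_c(Z)$. The next section shows that finite systems do determine $\alpha_c(Z)$ to leading order for large $Z$.
\end{rem}

\section{The critical charge for small fine structure constant}
Define
\begin{equation}\label{eq:Lambda}
\Lambda:=\sup_{\bA\in\cA,\ \bB\ne0}\ \frac{\int\varrho_{\bA}(x)|x|^{-1}\,\d x}{\int|\bB|^2},\qquad \kappa_*:=\frac1{8\pi\Lambda}.
\end{equation}

\begin{theorem}\label{thm:small}
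For every $\kappa>0$ with $\kappa\ne\kappa_*$ there is an $\alpha_0>0$ such that the following holds for $\alpha\le\alpha_0$.
\begin{enumerate}
\item If $Z\alpha^2\le\kappa<\kappa_*$, then all admissible states satisfy
\[
T+\av V+\eps F\ge-C_\kappa(1+Z)^2(N+K).
\]
\item If $Z\alpha^2\ge\kappa>\kappa_*$, then the energy is unbounded below for $K=1$ and an $N$ that depends only on $\kappa$.
\end{enumerate}
In particular $\lim_{Z\to\infty}Z\alpha_c(Z)^2=\kappa_*$.
\end{theorem}

The following bounds are proved in Appendix~\ref{sec:kappa}, independently of the rest of the paper. They show in particular that $0<\Lambda<\infty$.

\begin{proposition}\label{prop:kappa}
We have $0.54<\kappa_*\le9\pi^2/8$.
\end{proposition}

\begin{rem}
The number $\alpha_0$ comes from a compactness argument, so Theorem~\ref{thm:small} gives no numerical bound at $\alpha=1/137$. Clearly $\kappa_*\le Z_c\alpha^2$ with $Z_c$ from \eqref{eq:FLL}. We do not know whether degenerate zero modes make this inequality strict.
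\end{rem}

\section{Technical results \& preparations for the proofs of Theorems~\ref{thm:main}~\&~\ref{thm:small}}

\subsection{Four standard tools}

\subsubsection{An electrostatic inequality}
Let $\delta(x):=\min_k|x-R_k|$ and $D_k:=\frac12\min_{k'\ne k}|R_k-R_{k'}|$, with $\min\emptyset=\infty$. The inequality of Lieb and Yau \cite{LY}, in the form \cite[(12)]{LLS} with $\lambda=\frac12$, implies
\begin{equation}\label{eq:LY}
V\ge-Z^*\sum_j\frac1{\delta(x_j)}+\frac{Z^2}8\sum_k\frac1{D_k},\qquad Z^*:=Z+\sqrt{2Z}+\tfrac12 .
\end{equation}

\subsubsection{Smeared charges}
Let $d_a$ be the distance from particle $a$ to the nearest other particle. For $0<r_a\le d_a/2$ let $\omega_a$ be the uniform probability density on $B_{r_a}(x_a)$. These balls are disjoint. Put $\norm g_*:=\sup\{|\int gu|:u\in C_c^\infty,\ \norm{\nabla u}_2\le1\}$, so that $2\pi\norm g_*^2$ is the Coulomb energy of $g$. Newton's theorem gives Onsager's identity \cite{Ons}
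\begin{equation}\label{eq:Ons}
V[f]=2\pi\Big\lVert\sum_af(x_a)q_a\omega_a\Big\rVert_*^2-\frac35\sum_a\frac{f(x_a)^2q_a^2}{r_a}.
\end{equation}
To an admissible state we attach the finite measure
\[
\nu(G):=\Av{\sum_{a:\,x_a\in G}\frac1{d_a}},\qquad|\nu|:=\nu(\R^3).
\]
With $r_a=d_a/2$ we obtain, for a constant depending on $Z$,
\begin{equation}\label{eq:crude}
\av{V[f]}\ge-C\int f^2\,\d\nu .
\end{equation}

\subsubsection{Thinning}
The Coulomb energy is affine in each charge. Multiplying charges by numbers $p_a\in[0,1]$ therefore has the same effect as keeping particle $a$ with probability $p_a$, independently, and taking the mean. In particular nuclei of charge $Z$ can be replaced by nuclei of charge $Z'\ge Z$, each kept with probability $Z/Z'$. So \eqref{eq:stable} for $Z'$ implies \eqref{eq:stable} for $Z$.

\subsubsection{Localization of electrons}
Let $X$ be an operator on $L^2(\R^3)^2$ with $\norm X\le1$, and let $\gamma^{(k)}$ be the reduced density matrices of $\Psi$. There is a mixed state $\Psi^X$ with reduced density matrices $X^{\otimes k}\gamma^{(k)}(X^*)^{\otimes k}$. It is a convex combination of pure states in $\bigwedge^{N'}\overline{\ran X}$ with $0\le N'\le N$. See \cite[Section~3]{Lew}.

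\subsection{Local estimates for fermions}
Let $\bA\in H^1_{\loc}$. By a \emph{density matrix} we mean a trace class operator $\gamma=\sum_ip_i|\psi_i\rangle\langle\psi_i|$, with $0<p_i\le1$ and orthonormal $\psi_i\in H^1_{\loc}$, for which
\[
\rho:=\sum_ip_i|\psi_i|^2,\qquad\tau:=\sum_ip_i|\cD_{\bA}\psi_i|^2
\]
are locally integrable. For an admissible state, $\gamma=\gamma^{(1)}$ is a density matrix with $\int\rho=N$ and $\int\tau=T$. Adding a constant vector to $\bA$ is a change of gauge, and leaves $\rho$ and $\tau$ unchanged.

\begin{lemma}\label{lem:count}
For all $x\in\R^3$, $r>0$ and $\zeta\in C_c^\infty(\R^3;\R)$,
\begin{gather}
\int_{B_r(x)}\rho\le C+C\Big(r\int_{B_{2r}(x)}|\bB|^2\Big)^{3/4}+Cr^2\int_{B_{2r}(x)}\tau,\label{eq:count}\\
\norm{\zeta^2\rho}_3\le C\Tr(-\Delta)\zeta\gamma\zeta\le C_\zeta\big(1+\norm{\bA}^4_{L^6(\supp\zeta)}\big)\int_{\supp\zeta}(\rho+\tau).\label{eq:H1}
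\end{gather}
\end{lemma}

\begin{proof}
By scaling we take $x=0$ and $r=1$. Let $h$ be the operator with form $\norm{\cD_{\bA}\psi}^2$ on $H_0^1(B_2)^2$. This form is at least $\norm{(-i\nabla+\bA)\psi}^2-\int|\bB||\psi|^2$. By the magnetic Cwikel--Lieb--Rozenblum inequality \cite[Chapter~4]{LS}, $h$ has at most $C\int_{B_2}(|\bB|+\lambda)^{3/2}$ eigenvalues below $\lambda>0$. For $\zeta\in C_c^\infty(B_2;[0,1])$ we have $0\le\zeta\gamma\zeta\le1$, and hence
\[
\int\zeta^2\rho\le C\int_{B_2}(|\bB|+\lambda)^{3/2}+\frac2\lambda\int\big(\zeta^2\tau+|\nabla\zeta|^2\rho\big).
\]
Let $t_i=2-2^{-i}$ and $m_i=\int_{B_{t_i}}\rho$. Choose $\zeta=1$ on $B_{t_i}$, supported in $B_{t_{i+1}}$, with $|\nabla\zeta|\le2^{i+2}$, and choose $\lambda=2^{2i+9}$. Then
\[
m_i\le\frac{m_{i+1}}{16}+C8^i+C\Big(\int_{B_2}|\bB|^2\Big)^{3/4}+C\int_{B_2}\tau .
\]
Since $m_i\le\Tr\gamma<\infty$, iteration gives \eqref{eq:count}.

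For $f=\zeta\psi_i$, the H\"older and Sobolev inequalities give
\[
\norm{\nabla f}_2\le\norm{\cD_{\bA}f}_2+C\norm{\bA}_{L^6(\supp\zeta)}\norm f_2^{1/2}\norm{\nabla f}_2^{1/2}.
\]
Absorb the last factor, square and sum over $i$. Together with $\norm f_6\le C\norm{\nabla f}_2$ this gives \eqref{eq:H1}.
\end{proof}

Zero modes belong to $H^1_{\loc}$. Indeed $\cD_{\bA}(\zeta\psi)=-i\sigma\cdot\nabla\zeta\,\psi\in L^2$, and $\bA$ agrees near $\supp\zeta$ with an element of $\cA$. Applying Lemma~\ref{lem:count} to finite rank projections below $P_{\bA}$ we find $\varrho_{\bA}\in L^3_{\loc}$. The annihilation operators satisfy $\norm{c(f)}=\norm f_2$. So the density and the pair density of a zero-mode state obey
\begin{equation}\label{eq:pauli}
\rho\le\varrho_{\bA},\qquad\rho^{(2)}(x,y)\le\varrho_{\bA}(x)\varrho_{\bA}(y).
\end{equation}

\begin{lemma}\label{lem:limit}
Let $\bA_i\rightharpoonup\bA$ weakly in $H^1_{\loc}$, and let $\gamma_i$ be density matrices for $\bA_i$ with $\tau_i\to0$ in $L^1_{\loc}$. Suppose that $\gamma_i\to\gamma$ in the weak operator topology. Then $0\le\gamma\le P_{\bA}$, and $\rho_i$ converges in $L^2_{\loc}$ to the density of $\gamma$.
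\end{lemma}

\begin{proof}
For $f\in C_c^\infty(\R^3)^2$ we have $\cD_{\bA_i}f\to\cD_{\bA}f$ in $L^2$ and
\[
\langle\cD_{\bA_i}f,\gamma_i\cD_{\bA_i}f\rangle\le\norm f_2^2\int_{\supp f}\tau_i\to0 .
\]
So $\gamma$ vanishes on $\cD_{\bA}C_c^\infty$, whose orthogonal complement is $\ker\cD_{\bA}$. As $0\le\gamma\le1$, this gives $\gamma\le P_{\bA}$.

By Lemma~\ref{lem:count}, $\Tr(1-\Delta)\zeta\gamma_i\zeta$ is bounded for each $\zeta$. The Dirichlet Laplacian of a ball has compact resolvent, so $\zeta\gamma_i\zeta\to\zeta\gamma\zeta$ in trace norm. Hence $\rho_i$ converges in $L^1_{\loc}$. It is bounded in $L^3_{\loc}$ by \eqref{eq:H1}, so it converges in $L^2_{\loc}$.
\end{proof}

\subsection{The nuclear attraction with the sharp constant}

\begin{proposition}[One nucleus]\label{prop:one}
For each $\Lambda'>\Lambda$ there is a $C$ such that for all $\bA\in H^1_{\loc}$, all density matrices and all $r>0$,
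\[
\int_{B_r}\frac{\rho}{|x|}\le\Lambda'\int_{B_{2r}}|\nabla\bA|^2+Cr\int_{B_{2r}}\tau+\frac Cr .
\]
\end{proposition}

\begin{proof}
Suppose that $(\bA_i,\gamma_i,r_i)$ violates the inequality with $C=i$. All terms scale alike, so we may assume that the left side equals $1$. Then
\[
r_i>i,\qquad\int_{B_{2r_i}}|\nabla\bA_i|^2<\frac1{\Lambda'},\qquad r_i\int_{B_{2r_i}}\tau_i<\frac1i .
\]
Subtract from $\bA_i$ its mean over $B_{2r_i}$. The Sobolev--Poincar\'e inequality then bounds $\norm{\bA_i}_{L^6(B_{2r_i})}$. Along a subsequence Lemma~\ref{lem:limit} applies, with a limit $\bA\in\cA$ such that $\int|\bB|^2\le1/\Lambda'$. For each fixed $R\ge1$ we get
\[
\lim_{i\to\infty}\int_{B_R}\frac{\rho_i}{|x|}\le\int\frac{\varrho_{\bA}}{|x|}\le\frac\Lambda{\Lambda'}<1 .
\]
By \eqref{eq:count}, $r^{-1}\int_{B_r}\rho_i\le C(r^{-1/4}+r/(ir_i))$ for $1\le r\le r_i$. Summing over $r=2^{-k}r_i\ge R$ gives
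\[
\int_{B_{r_i}\setminus B_R}\frac{\rho_i}{|x|}\le C\Big(R^{-1/4}+\frac1i\Big).
\]
For large $R$ this contradicts the normalization.
\end{proof}

\begin{proposition}[Many nuclei]\label{prop:many}
For each $\Lambda'>\Lambda$ there is a $C_1$ such that for all admissible states and all $L>0$,
\[
\int\frac\rho\delta\le\Lambda'F+C_1\Big(\sum_k\frac1{D_k}+LT+\frac{N+K}L\Big).
\]
\end{proposition}

\begin{proof}
Use the Coulomb gauge and put $r_k=\frac12\min(D_k,L)$. The balls $B_{2r_k}(R_k)$ are disjoint. Fix $\Lambda''\in(\Lambda,\Lambda')$. By Proposition~\ref{prop:one} the balls $B_{r_k}(R_k)$ contribute at most $\Lambda''F+CLT+C\sum_kr_k^{-1}$. The set $\{\delta\ge L\}$ contributes at most $N/L$.

Let $G$ be the remaining set and
\[
G':=\{y:\ \delta(y)\le2L,\ |y-R_k|\ge\tfrac45r_k\text{ for all }k\}.
\]
If $x\in G$ and $|y-x|<\delta(x)/5$, then $y\in G'$, $\frac45\le\delta(y)/\delta(x)\le\frac65$ and $|x-y|<\delta(y)/4$. By Fubini's theorem, \eqref{eq:count} and Young's inequality, for any $\eta>0$,
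\begin{align*}
\int_G\frac\rho\delta&\le C\int_{G'}\frac{\d y}{\delta(y)^4}\int_{B_{\delta(y)/4}(y)}\rho\\
&\le\int_{G'}\frac{\d y}{\delta(y)^4}\Big(C_\eta+\int_{B_{\delta(y)/2}(y)}\big(\eta\,\delta(y)|\bB|^2+C\delta(y)^2\tau\big)\Big).
\end{align*}
Now $\int_{G'}\delta^{-4}\le C\sum_kr_k^{-1}$. For each $x$, the integral of $\delta(y)^{-3}$ over $\{y:|x-y|<\delta(y)/2\}$ is at most $C$. So the right side is at most $C_\eta\sum_kr_k^{-1}+C\eta F+CLT$. Choose $C\eta=\Lambda'-\Lambda''$.
\end{proof}

\subsection{Nearest neighbours}

\begin{lemma}\label{lem:nu}
For each $Z>0$ there is a $C$ such that every admissible state with $\av V\le0$ satisfies $|\nu|\le C(F+T+N+K)$.
\end{lemma}

\begin{proof}
Write $W=F+T+N+K$ and $S=\sum_j\delta(x_j)^{-1}$. Use Proposition~\ref{prop:many} with $\Lambda'=2\Lambda$ and $L=1$, and pick $Z'\ge Z$ so large that $C_1((Z')^*+1)\le(Z')^2/8$. Keep each nucleus with probability $p=Z/Z'$ and give it the charge $Z'$. Let $V'$ and $S'$ refer to the resulting system. By \eqref{eq:LY} and Proposition~\ref{prop:many}, $\av{V'}\ge\av{S'}-CW$. The mean of $V'$ is $V$. The mean of $S'$ is at least $pS$, because the nucleus closest to a given electron is kept with probability $p$. Hence $\av S\le CW$.

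Now fix the positions of all particles. By \eqref{eq:LY} every subsystem has Coulomb energy at least $-Z^*S$. By thinning, $V[f]\ge-4Z^*S$ whenever $0\le f\le2$. Let $\mathcal M$ be a set of disjoint pairs of particles of equal charge. For each pair, independently, let $f$ take the values $(2,0)$ or $(0,2)$ with equal probability, and let $f=1$ on the other particles. The mean of $V[f]$ is $V$ without the interactions inside the pairs. Therefore
\begin{equation}\label{eq:match}
\sum_{\{a,b\}\in\mathcal M}\frac{q_aq_b}{|x_a-x_b|}\le V+4Z^*S .
\end{equation}

Join each particle to one of its nearest neighbours. Two particles with the same nearest neighbour are seen from it under an angle of at least $\pi/3$, so this graph has bounded degree. The inverse lengths of the edges between an electron and a nucleus thus add up to at most $CS$. The other edges can be divided into a bounded number of sets $\mathcal M$ as above. By \eqref{eq:match}, $\sum_ad_a^{-1}\le C(V+4Z^*S)+CS$. Now take expectations.
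\end{proof}

\subsection{Two lemmas on dyadic cubes}

\begin{lemma}\label{lem:heavy}
Let $\mu$ be a finite measure on $\R^3$ and $t>0$. The sum of $1/l(Q)$ over all dyadic cubes with $l(Q)\mu(Q)>t$ is at most $2\mu(\R^3)/t$.
\end{lemma}

\begin{proof}
The sides of these cubes are bounded below, so each of them contains a minimal one. The minimal ones are disjoint. A minimal cube $Q$ and all its ancestors together contribute $2/l(Q)<2\mu(Q)/t$.
\end{proof}

For a cube $Q$ let $u_Q$ be the affine function with the same mean value and the same mean gradient on $Q$ as $u$. Put
\[
\beta(u,Q):=l(Q)^{-2}\int_Q|u-u_Q|^2 .
\]
The next lemma is an averaged $L^2$ case of a theorem of Dorronsoro \cite{Dor}.

\begin{lemma}\label{lem:affine}
Let $u\in L^6$ with $\nabla u\in L^2$. Shift the dyadic grid by a vector that is uniformly distributed in $[0,1)^3$. Then the mean of $\sum_{l(Q)\le1}\beta(u,Q)$ is at most $C\norm{\nabla u}_2^2$.
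\end{lemma}

\begin{proof}
Let $Q=[0,l)^3$ and $y\in Q$. The function $z\mapsto(u-u_{z+Q})(z+y)$ is obtained from $u$ by the Fourier multiplier $e_\xi(y)-(e_\xi)_Q(y)$, where $e_\xi(y)=e^{i\xi\cdot y}$. This multiplier is bounded by $Cl^2|\xi|^2$, by Taylor's formula. It is also bounded by $C$, since the mean gradient is a boundary integral. By Plancherel's theorem the mean in question is at most
\[
C\int|\widehat u(\xi)|^2\sum_{l\ \mathrm{dyadic}}l^{-2}\min(l^4|\xi|^4,1)\,\d\xi\le C\int|\xi|^2|\widehat u(\xi)|^2\,\d\xi.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main}~\&~\ref{thm:small}}

\subsection{Strategy}
The main work is part (2) of Theorem~\ref{thm:main}. We proceed in three steps.
\begin{enumerate}
\item By compactness, \eqref{eq:Z} extends to all states of bounded local density, at the price of a large multiple of the kinetic energy.
\item We divide space into cubes on whose scale the density is bounded, and on which the electric and magnetic potentials are nearly affine.
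\item In each cube we slide a thin slab parallel to the mean magnetic field, and compare the energy of the cube with the average energy of the slab.
\end{enumerate}
Sliding a window of fixed size is the method of \cite{CLY,GS}. Here the size must vary from place to place. We achieve this by writing the Coulomb energy as the integral of the squared electric field, as in \cite{Ons,RS}. Our length scale is modelled on the one in \cite{BFFGS}. The slab is needed because closing up the flux that leaves a window of general shape costs a fixed fraction of the field energy.

\subsection{Proof of Theorem~\ref{thm:main}, Part 1: Condition (Z) is necessary}
Consider a zero-mode state, and let $\bA'\in\cA$ satisfy $\nabla\times\bA'=\bB$ in $U$. Then $\bA-\bA'=\nabla g$ in $U$. The function $\chi=\sqrt\theta$ is Lipschitz, because $\theta\ge0$ has bounded second derivatives. Let $X$ be multiplication by $e^{ig}\chi$. For $\psi\in\ker\cD_{\bA}$ we have $|\cD_{\bA'}X\psi|=|\nabla\chi||\psi|$.

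Take the electrons in the state $\Psi^X$ and keep nucleus $k$ with probability $\theta(R_k)$. The mean kinetic energy in the potential $\bA'$ is $\int|\nabla\chi|^2\rho\le C\cN(U)$. The mean Coulomb energy is $\av{V[\theta]}$, and the mean number of particles is at most $\cN(U)$. Averaging \eqref{eq:stable} and minimizing over $\bA'$ gives \eqref{eq:Z}.\qed

\subsection{Proof of Theorem~\ref{thm:main}, Part 2: Condition (Z) is sufficient}
Assume Condition (Z) at $(Z,\alpha)$. From now on constants may depend on $Z$ and $\alpha$.

\subsubsection{From zero modes to general states in one box}

\begin{lemma}\label{lem:box}
Let $U$, $\theta$ and $C_0$ be as in \eqref{eq:Z}. For every $n'\ge1$ there is an $M\ge1$ with the following property. If an admissible state satisfies $\nu(U)\le n'$ and $\int_{B_r}|\nabla\bA|^2\le n'r^4$ for all $r\ge1$, then
\begin{equation}\label{eq:box}
\av{V[\theta]}+\eps F_U(\bB)\ge-(C_0+1)\cN(U)-M\int_{B_M}\tau .
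\end{equation}
\end{lemma}

\begin{proof}
Suppose that a sequence of states violates \eqref{eq:box} with $M=i$. By \eqref{eq:crude}, $\av{V[\theta]}_{\Psi_i}\ge-Cn'$. Hence $F_U(\bB_i)$ and $\cN_i(U)$ are bounded, and $\tau_i\to0$ in $L^1_{\loc}$. Since $\av{V[\theta]}_{\Psi_i}<0$, there is a nucleus in $U$, so $\cN_i(U)\ge1$.

Subtract from $\bA_i$ its mean over $B_1$. Along a subsequence Lemma~\ref{lem:limit} applies, with a limit $\bA\in H^1_{\loc}$. Taking weak limits of almost optimal extensions, we find
\begin{equation}\label{eq:lsc}
F_U(\bB)\le\liminf_iF_U(\bB_i).
\end{equation}
Write $P=P_{\bA}$. With the potential $\bA$ and the nuclei of the $i$th state, $\Psi_i^P$ is a mixture of zero-mode states, and so it satisfies \eqref{eq:Z}. We compare it with $\Psi_i$.

Both $\gamma_i$ and $P\gamma_iP$ converge weakly to $\gamma=P\gamma P$. By Lemma~\ref{lem:limit} the difference of their densities tends to zero in $L^2(U)$. The number of nuclei in $U$ is bounded. So $\cN(U)$ and the attractive part of $\av{V[\theta]}$ change by $o(1)$ when $\Psi_i$ is replaced by $\Psi_i^P$.

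For the repulsion of the electrons we use the decomposition of Fefferman and de la Llave \cite{FdL},
\[
\frac{\theta(x)\theta(y)}{|x-y|}=\int_0^\infty\!\!\int_{\R^3}u(x)^2u(y)^2\,\frac{\d z\,\d r}{\pi r^5},\qquad u=u_{z,r}:=\sqrt\theta\,\mathbf 1_{B_r(z)}.
\]
If $(f_k)$ is an orthonormal basis of $L^2(\R^3)^2$, the repulsion in $\Psi_i$ equals
\[
\frac12\int_0^\infty\!\!\int_{\R^3}\sum_{k,k'}\norm{c(uf_k)c(uf_{k'})\Psi_i}^2\,\frac{\d z\,\d r}{\pi r^5}.
\]
For $\Psi_i^P$ the summand is $\norm{c(Puf_k)c(Puf_{k'})\Psi_i}^2$. For every $f$,
\[
\norm{c((1-P)f)\Psi_i}^2=\langle(1-P)f,\gamma_i(1-P)f\rangle\to0 .
\]
Annihilation operators are bounded and anticommute, so the difference of the two summands tends to zero. The summand for $\Psi_i^P$ is at most $\norm{Puf_k}^2\norm{Puf_{k'}}^2$. Summing and integrating this bound gives
\[
\iint\frac{(\theta\varrho_{\bA})(x)\,(\theta\varrho_{\bA})(y)}{|x-y|}\,\d x\,\d y<\infty .
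\]
Dominated convergence, applied to the positive part of the difference, now yields $\av{V[\theta]}_{\Psi_i^P}\le\av{V[\theta]}_{\Psi_i}+o(1)$. Together with \eqref{eq:Z} and \eqref{eq:lsc} this gives
\[
-C_0\cN_i(U)\le\av{V[\theta]}_{\Psi_i}+\eps F_U(\bB_i)+o(1)\le-(C_0+1)\cN_i(U)+o(1),
\]
which contradicts $\cN_i(U)\ge1$.
\end{proof}

\subsubsection{The slab}
We use four parameters, to be chosen in this order: $s\in(0,\frac1{10})$, an integer $I\ge1$, and numbers $1\le n\le n'$. Constants $C$ depend on none of them, and constants $C_s$ depend only on $s$. Let
\[
\Pi:=(-s^2,s^2)\times(-1,1)^2,\qquad U:=(1+s)\Pi .
\]
Fix $\theta\in C_c^\infty(U;[0,1])$ equal to $1$ on $\Pi$, and $\zeta\in C_c^\infty((1+2s)\Pi;[0,1])$ equal to $1$ on $U$. Note that $(1+2s)\Pi\subset B_2$. Let $M$ be the constant of Lemma~\ref{lem:box} for $U$, $\theta$ and $n'$.

There is an $\bA^0\in\cA$ with
\begin{equation}\label{eq:slab}
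\nabla\times\bA^0=\be_3\ \text{ in }U,\qquad\int_{\R^3\setminus U}|\nabla\bA^0|^2\le Cs|\Pi| .
\end{equation}
Take $\bA^0=g(x_1)\xi(x)\be_2$. Here $g$ is continuous, with $g(t)=t$ for $|t|\le(1+s)s^2$ and $g'=0$ elsewhere. The cutoff $\xi$ equals $1$ on $(1+s)(-1,1)^3$, vanishes outside $(1+2s)(-1,1)^3$, and satisfies $|\nabla\xi|\le C/s$. Outside $U$, each of $|g'\xi|^2$ and $|g\nabla\xi|^2$ has integral at most $Cs^3$, while $|\Pi|=8s^2$.

\subsubsection{The local length scale}
Fix an admissible state in the Coulomb gauge with $\av V<0$. Define
\[
\ell(x):=\max\{r\le1:\ r\,\nu(B_r(x))\le n\}.
\]
This function is $1$-Lipschitz and bounded away from zero. We claim that
\begin{equation}\label{eq:Y}
Y:=\Av{\sum_a\frac1{\ell(x_a)}}\le N+K+Cn^{-1/4}|\nu| .
\end{equation}
Indeed $1/\ell\le1+\sum_{k\ge0}2^k\mathbf 1_{\{\ell<2^{-k}\}}$. Consider the terms of the resulting sum over $a$ and $k$. Those with $2^k\le n^{-1/4}/d_a$ add up to at most $2n^{-1/4}\sum_ad_a^{-1}$. For the others, observe that $\{\ell<2^{-k}\}$ is covered by the triples $3Q$ of the dyadic cubes with $l(Q)=2^{-k}$ and $l(Q)\nu(Q)>n/27$. Each $3Q$ contains at most $Cn^{3/4}$ particles with $d_a>n^{-1/4}l(Q)$. By Lemma~\ref{lem:heavy} these terms add up to at most $Cn^{3/4}|\nu|/n$. This proves \eqref{eq:Y}.

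Shift the dyadic grid at random as in Lemma~\ref{lem:affine}. Let $\cP_0$ be the partition of $\R^3$ into the maximal cubes of this grid with $4l(Q)\le\inf_Q\ell$. For $0\le i<I$ let $\cP_i$ be obtained from $\cP_0$ by subdividing $i$ times. No cube belongs to two of these partitions. By maximality and the Lipschitz bound,
\begin{equation}\label{eq:size}
\frac{\ell(x)}{12}\le2^il(Q)\le\frac{\ell(x)}4,\qquad l(Q)\nu(Q)\le n\qquad(x\in Q\in\cP_i).
\end{equation}
Let $\Sigma_i$ be the union, over $Q\in\cP_i$, of the layers $\{x\in Q:\dist(x,\partial Q)\le5s\,l(Q)\}$. For given $x$ and $i$, \eqref{eq:size} leaves at most two possible values for the side of the cube containing $x$, whatever the shift. Hence
\begin{equation}\label{eq:layer}
\operatorname{Prob}(x\in\Sigma_i)\le Cs\qquad\text{for all }x\text{ and }i .
\end{equation}

We smear the charges with the radii
\[
r_a:=\min\big(d_a/2,\ 2^{-I}s\,\ell(x_a)/48\big),
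\]
which depend neither on the shift nor on $i$. If $B_{r_a}(x_a)$ meets a cube $Q\in\cP_i$, then $r_a\le s\,l(Q)/2$ by \eqref{eq:size} and the Lipschitz bound. Let $\omega=\sum_aq_a\omega_a$ and $\phi=\omega*|x|^{-1}$. Then \eqref{eq:Ons} reads
\begin{equation}\label{eq:field}
V=\frac1{8\pi}\int|\nabla\phi|^2-\frac35\sum_a\frac{q_a^2}{r_a}.
\end{equation}
Since $\av V<0$, it follows that
\begin{equation}\label{eq:J}
J:=F+\Av{\int|\nabla\phi|^2+\sum_a\frac1{r_a}}\le F+C|\nu|+C_s2^IY .
\end{equation}

\subsubsection{Sliding the slab in one cube}
Let $Q\in\cP_i$, and rescale so that $l(Q)=1$. Put $\wt\bA=\bA-\bA_Q$ and $\wt\phi=\phi-\phi_Q$. Subtracting these affine functions does not increase the Dirichlet integrals over $Q$. Let $\bb=\nabla\times\bA_Q$ be the mean of $\bB$ on $Q$, and choose $O\in SO(3)$ with $\bb=|\bb|O\be_3$.

For $z\in Q$ with $\dist(z,\partial Q)>3s$, let $U_z$, $\theta_z$ and $\zeta_z$ be the images of $U$, $\theta$ and $\zeta$ under $x\mapsto z+sOx$. They are supported in $Q$, at distance more than $s$ from $\partial Q$. On the set of these $z$ we use the measure $\d m=(s^3\int\theta^2)^{-1}\d z$. Its total mass is at most $(s^3|\Pi|)^{-1}$, and
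\begin{equation}\label{eq:overlap}
\mathbf 1_{Q\setminus\Sigma_i}\le\int\theta_z^2\,\d m\le\mathbf 1_Q,\qquad\int\mathbf 1_{U_z}\d m\le1+Cs,\qquad\int\mathbf 1_{\supp\zeta_z\setminus U_z}\d m\le Cs .
\end{equation}

\medskip
\paragraph{\textit{The magnetic energy}}
The potential
\[
\zeta_z(x)\wt\bA(x)+|\bb|\,sO\bA^0\big(O^{-1}(x-z)/s\big)
\]
belongs to $\cA$, and its curl equals $\bB$ in $U_z$. By \eqref{eq:slab},
\[
F_{U_z}(\bB)\le\int_{U_z}|\bB|^2+C\int_{\supp\zeta_z\setminus U_z}|\nabla\wt\bA|^2+C_s\int_Q|\wt\bA|^2+Cs^4|\Pi||\bb|^2 .
\]
With \eqref{eq:overlap} this gives
\begin{equation}\label{eq:mag}
\int F_{U_z}(\bB)\,\d m\le\int_Q|\bB|^2+Cs\int_Q|\nabla\bA|^2+C_s\beta(\bA,Q).
\end{equation}

\paragraph{\textit{The Coulomb energy}}
Fix the positions of the electrons, and let $N_Q$ be the number of particles in $Q$. Let $u\in C_c^\infty$ with $\norm{\nabla u}_2\le1$, so that $\norm u_{H^1(Q)}\le C$. Since $4\pi\omega=-\Delta\wt\phi$,
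\[
4\pi\int u\,\theta_z\omega=\int\theta_z\nabla\wt\phi\cdot\nabla u-\int\wt\phi\ \nabla\cdot(u\nabla\theta_z).
\]
Hence
\begin{equation}\label{eq:el1}
4\pi\norm{\theta_z\omega}_*\le\norm{\theta_z\nabla\wt\phi}_2+C_s\beta(\phi,Q)^{1/2}.
\end{equation}
We still have to replace $\theta_z\omega$ by $\sum_a\theta_z(x_a)q_a\omega_a$. Only the balls $B_{r_a}(x_a)$ that meet $\supp\theta_z$ matter, and they lie in $Q$. On such a ball the function $\theta_z(x_a)-\theta_z$ is bounded by $C_sr_a$, and its mean is bounded by $C_sr_a^2$. Split $u$ into its mean on the ball and the remainder, and use Poincar\'e's inequality. This gives
\[
\Big|\int(\theta_z(x_a)-\theta_z)\,u\,\omega_a\Big|\le C_sr_a^{1/2}\norm u_{H^1(B_{r_a}(x_a))}.
\]
The balls are disjoint and $r_a\le1$, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:el2}
\Big\lVert\sum_a\theta_z(x_a)q_a\omega_a-\theta_z\omega\Big\rVert_*\le C_sN_Q^{1/2}.
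\end{equation}
Insert \eqref{eq:el1} and \eqref{eq:el2} in \eqref{eq:Ons}, and integrate using \eqref{eq:overlap}:
\begin{equation}\label{eq:el}
\int V[\theta_z]\,\d m\le\frac{1+s}{8\pi}\int_Q|\nabla\phi|^2-\frac35\sum_{x_a\in Q\setminus\Sigma_i}\frac{q_a^2}{r_a}+C_s\big(\beta(\phi,Q)+N_Q\big).
\end{equation}

\paragraph{\textit{The lower bound}}
We return to the original scale and set
\[
\mathcal E(Q):=\int\big(\av{V[\theta_z]}+\eps F_{U_z}(\bB)\big)\,\d m .
\]
The bounds \eqref{eq:mag} and \eqref{eq:el} keep their form, except that $N_Q$ becomes $N_Q/l(Q)$. Call $Q$ \emph{good} if
\[
l(Q)\int_{B_{rl(Q)}(x)}|\nabla\bA|^2\le n'r^4\qquad\text{for all }x\in Q\text{ and }r\ge1,
\]
and \emph{bad} otherwise. If $Q$ is good, then by \eqref{eq:size} Lemma~\ref{lem:box} applies to each $U_z$, after a rigid motion and a dilation by the factor $s\,l(Q)$. Thus
\begin{equation}\label{eq:good}
\mathcal E(Q)\ge-C_s\frac{\cN(Q)}{l(Q)}-C_sM\,l(Q)\int_{\dist(x,Q)\le Ml(Q)}\tau .
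\end{equation}
If $Q$ is bad, we use \eqref{eq:crude}, \eqref{eq:size} and \eqref{eq:overlap} to get
\begin{equation}\label{eq:bad}
\mathcal E(Q)\ge-C\nu(Q)\ge-Cn/l(Q).
\end{equation}

\subsubsection{Summation over the cubes}
If $Q$ is bad, then for some $k\ge0$ it meets the triple of a dyadic cube $Q'$ with
\[
l(Q')=2^kl(Q),\qquad l(Q')\int_{Q'}|\nabla\bA|^2>2^{5k}n'/C .
\]
For given $k$ and $Q'$ there are at most $C2^{3k}$ such cubes $Q$. By Lemma~\ref{lem:heavy},
\[
\sum_{Q\ \mathrm{bad}}\frac1{l(Q)}\le\sum_{k\ge0}C2^{4k}\frac F{2^{5k}n'}\le\frac{CF}{n'}.
\]
By \eqref{eq:size}, $\sum_Q\cN(Q)/l(Q)\le12\cdot2^IY$. A given point is within distance $Ml(Q)$ of at most $CM^3$ cubes $Q$ of each size, and the dyadic sizes $l(Q)\le\frac14$ have a bounded sum. Summing \eqref{eq:good} and \eqref{eq:bad} therefore gives
\begin{equation}\label{eq:lower}
\sum_{Q\in\cP_i}\mathcal E(Q)\ge-C_s2^IY-C\frac n{n'}F-C_sM^4T .
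\end{equation}
On the other hand \eqref{eq:field}, \eqref{eq:mag} and \eqref{eq:el} give
\begin{multline}\label{eq:upper}
\sum_{Q\in\cP_i}\mathcal E(Q)\le\av V+\eps F+CsJ+C\Av{\sum_{x_a\in\Sigma_i}\frac1{r_a}}\\
+C_s\sum_{Q\in\cP_i}\big(\beta(\bA,Q)+\av{\beta(\phi,Q)}\big)+C_s2^IY .
\end{multline}
Now average over the shift and over $i\in\{0,\dots,I-1\}$. By \eqref{eq:layer} the term with $\Sigma_i$ has mean at most $CsJ$. By Lemma~\ref{lem:affine}, and because the partitions have no cube in common, the terms with $\beta$ have mean at most $C_sJ/I$. Combining \eqref{eq:lower}, \eqref{eq:upper}, \eqref{eq:J} and \eqref{eq:Y} we arrive at
\begin{multline*}
\av V+\eps F\ge-\Big(Cs+\frac{C_s}I+\frac{C_s2^I}{n^{1/4}}+\frac{Cn}{n'}\Big)(F+|\nu|)\\
-C_sM^4T-C_s2^I(N+K).
\end{multline*}
Given $\eta>0$, we choose $s$, $I$, $n$ and $n'$ in turn so that the large bracket is at most $\eta$. By Lemma~\ref{lem:nu},
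\[
C_\eta T+\av V+(\eps+C\eta)F\ge-C_\eta(N+K),
\]
where $C$ does not depend on $\eta$. For $\av V\ge0$ this holds trivially. By the scaling remark after \eqref{eq:stable}, matter is stable with $\eps+C\eta$ in place of $\eps$. As $\eta$ is arbitrary, the theorem is proved.\qed

\subsection{Proof of Theorem~\ref{thm:small}}
Let $\kappa<\kappa_*$. Choose $\Lambda'>\Lambda$ with $8\pi\kappa\Lambda'<1$, and let $C_1$ be the constant of Proposition~\ref{prop:many}. That proposition with $L=1/(C_1Z^*)$, together with \eqref{eq:LY}, gives
\[
T+\av V+\eps F\ge(\eps-Z^*\Lambda')F+\Big(\frac{Z^2}8-C_1Z^*\Big)\sum_k\frac1{D_k}-(C_1Z^*)^2(N+K).
\]
If $Z\alpha^2\le\kappa$, then $\eps\ge Z/(8\pi\kappa)$. Since $Z^*/Z\to1$ as $Z\to\infty$, there is a $Z_0=Z_0(\kappa)$ such that the first two terms are non-negative for $Z\ge Z_0$. Put $\alpha_0=(\kappa/Z_0)^{1/2}$. For $\alpha\le\alpha_0$, the case $Z<Z_0$ follows from the case $Z=Z_0$ by thinning. This proves (1).

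Let $\kappa>\kappa_*$. By \eqref{eq:Lambda} there are an $\bA\in\cA$ and orthonormal zero modes $\psi_1,\dots,\psi_N$ with
\[
g:=\sum_{i=1}^N\int\frac{|\psi_i|^2}{|x|}-\frac F{8\pi\kappa}>0 .
\]
Take their Slater determinant, with one nucleus at the origin. It is admissible with $T=0$, and its electronic repulsion $w$ does not depend on $Z$. If $Z\alpha^2\ge\kappa$, then $\av V+\eps F\le w-Zg\le w-\kappa g/\alpha^2$, which is negative for small $\alpha$. Shrinking the state sends the energy to $-\infty$. This proves (2).

The last statement follows from Theorem~\ref{thm:main} by taking $\alpha=(\kappa/Z)^{1/2}$.\qed

\appendix

\section{Proof of Proposition~\ref{prop:kappa}}\label{sec:kappa}
The zero mode of \cite{LoY} has $|\psi|^2=\pi^{-2}(1+|x|^2)^{-2}$ and $|\bB|=12(1+|x|^2)^{-2}$. So $\int|\psi|^2/|x|=2/\pi$ and $F=18\pi^2$, which gives $\kappa_*\le9\pi^2/8$.

For the lower bound let $\bA\in\cA$ and $p_{\bA}=-i\nabla+\bA$, with components $p_1,p_2,p_3$. As in \cite{FL} we use the refined Kato inequality
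\[
|p_{\bA}\psi|^2\ge\tfrac32\big|\nabla|\psi|\big|^2\qquad(\psi\in\ker\cD_{\bA}).
\]
To see it, choose the first axis along $\nabla|\psi|$ at the given point. Then $|\nabla|\psi||\le|p_1\psi|$, and the equation gives $|p_1\psi|^2\le2(|p_2\psi|^2+|p_3\psi|^2)$.

Let $v_1\ge v_2\ge\dots$ be the eigenvalues of the form $\int|\psi|^2/|x|$ on a finite dimensional subspace of $\ker\cD_{\bA}$. Let $\psi$ be a unit vector in the span of the first $i$ eigenvectors. The Coulomb uncertainty principle gives $v_i\le\int|\psi|^2/|x|\le\norm{\nabla|\psi|}_2$. Since $\cD_{\bA}^2=p_{\bA}^2+\sigma\cdot\bB$ as forms,
\[
\big\langle\psi,(p_{\bA}^2+\tfrac43\sigma\cdot\bB)\psi\big\rangle=-\tfrac13\norm{p_{\bA}\psi}_2^2\le-\tfrac12v_i^2 .
\]
So the $i$th eigenvalue $e_i$ of $p_{\bA}^2+\frac43\sigma\cdot\bB$ satisfies $e_i\le-v_i^2/2$.

For a Hermitian matrix potential $W$, the negative eigenvalues of $p_{\bA}^2+W$ obey the Lieb--Thirring inequality
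\[
\sum_i|e_i|^{1/2}\le\frac{2.912}{32\pi}\int\operatorname{tr}W_-^2 .
\]
Here $1/(32\pi)$ is the semiclassical constant. The inequality follows by the lifting argument of Laptev and Weidl \cite{LW}, which allows for magnetic fields, from the one-dimensional operator-valued inequalities with exponents $\frac12$, $1$ and $\frac32$. These hold with $2$, $1.456$ and $1$ times the semiclassical constant, by \cite{HLW}, \cite{FHJN} and \cite{LW} respectively. The matrix $\sigma\cdot\bB$ has the single negative eigenvalue $-|\bB|$, and so
\[
\sum_iv_i\le\sqrt2\cdot\frac{2.912}{32\pi}\cdot\frac{16}9\,F .
\]
Taking the supremum over the subspace, we get $\kappa_*\ge9/(4\sqrt2\cdot2.912)>0.54$.\qed

\end{document}
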